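\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Projections onto Bergman spaces]{Bounded projections onto Bergman spaces of Reinhardt domains: the sharp range}
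\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bergman space $A^p$, $1\le p<\infty$, is shown to be complemented in $L^p$ on every pseudoconvex Reinhardt domain in $\C^n$ if and only if $(n-2)p<3n-2$. Outside this range a bounded convex domain gives a counterexample. The corresponding sharp range is found for the monomial basis projection. For $n=2$, the $L^p$ boundedness of the Bergman and sub-Bergman projections is characterized by the norms of monomials. The main tool is a decoupling inequality that holds uniformly over all convex bodies.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cR\subset\C^n$ be a Reinhardt domain, let $1\le p<\infty$, and let $q$ be conjugate to $p$. The Bergman space $A^p(\cR)$ consists of the holomorphic functions in $L^p(\cR)$. It is the closed span of the Laurent monomials $e_\alpha(z)=z^\alpha$ that it contains, and the set of their indices is written $\cS(\cR,L^p)$. Already in $\C^2$, the Bergman projection $\bm B$ can be unbounded on $L^p$ for every $p\ne2$ \cite{EM}. This raises three questions.

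\begin{description}
\item[\rm(Q1)] Is there any bounded projection of $L^p(\cR)$ onto $A^p(\cR)$?
\item[\rm(Q2)] Is such a projection given by a formula in the monomials?
\item[\rm(Q3)] When does the $L^2$-nearest point of $A^p(\cR)$ define such a projection?
\end{description}

The answers involve the exponent
\[
p_n=\frac{3n-2}{n-2}\quad(n\ge3),\qquad p_1=p_2=\infty .
\]
Thus $p_3=7$, $p_4=5$, and $p_n>3$ for all $n$. The main result settles (Q1) for the class of pseudoconvex Reinhardt domains.

\begin{theorem}\label{T:main}
Let $n\ge1$ and $1\le p<\infty$.
\begin{itemize}
\item[(i)] If $p<p_n$, every pseudoconvex Reinhardt domain $\cR\subset\C^n$ admits a projection of $L^p(\cR)$ onto $A^p(\cR)$ whose norm is bounded in terms of $n$ and $p$ alone.
\item[(ii)] If $p\ge p_n$, the bounded convex Reinhardt domain $\cV_n$ defined in \eqref{E:Vn} admits no bounded projection of $L^p(\cV_n)$ onto $A^p(\cV_n)$.
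\end{itemize}
\end{theorem}

For (Q2), Chakrabarti and Edholm \cite{CE} introduced the \emph{monomial basis projection}
\[
\bm M^pf=\sum_{\alpha\in\cS(\cR,L^p)}\frac{\langle f,\,e_\alpha|e_\alpha|^{p-2}\rangle}{\|e_\alpha\|_p^p}\,e_\alpha,\qquad 1<p<\infty .
\]
If $\bm P$ is an integral operator, $|\bm P|$ denotes the operator obtained by taking the modulus of its kernel.

\begin{theorem}\label{T:MBP}
Let $1<p<\infty$. The operator $\bm M^p$ is bounded on $L^p(\cR)$ for every pseudoconvex Reinhardt domain $\cR\subset\C^n$ if and only if $\max(p,q)<p_n$. If $n\le2$, then $|\bm M^p|$ is bounded as well.
\end{theorem}

For (Q3), let $\cR$ be bounded and $p\ge2$. The \emph{sub-Bergman projection} $\wt{\bm B^p}$ of Chakrabarti, Edholm and McNeal \cite{CEM} is the orthogonal projection onto the $L^2$ closure of $A^p(\cR)$.

\begin{theorem}\label{T:sub}
Let $\cR\subset\C^n$ be a bounded pseudoconvex Reinhardt domain and let $2\le p<p_n$. Then $\wt{\bm B^p}$ is bounded on $L^p(\cR)$ if and only if
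\begin{equation}\label{E:test}
\sup_{\alpha\in\cS(\cR,L^p)}\frac{\|e_\alpha\|_p\,\|e_\alpha\|_q}{\|e_\alpha\|_2^2}<\infty .
\end{equation}
In that case $\wt{\bm B^p}g$ is the unique $L^2$-nearest element of $A^p(\cR)$ to $g\in L^p(\cR)$. If $n\le2$, condition \eqref{E:test} also implies that $|\wt{\bm B^p}|$ is bounded on $L^p(\cR)$.
\end{theorem}

Earlier results on these questions concern special families of domains. In \cite{CEM}, $|\wt{\bm B^p}|$ is proved to be bounded on the Hartogs triangles of rational exponent. That theorem is recovered from Theorem \ref{T:sub} in Section \ref{S:appl}. In \cite{CE}, $|\bm M^p|$ is proved to be bounded on monomial polyhedra; see also \cite{BhG}. That result holds for all $1<p<\infty$ in every dimension, so particular domains can do better than the universal range found here. The $L^p$ range of $\bm B$ on monomial polyhedra is determined in \cite{BCEM}, and other Reinhardt domains are treated in \cite{Huo}. For general domains, (Q1) is posed by Chen and Zhang \cite[Problem 13]{CZ}.

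The number $p_n$ has appeared before. It is the critical exponent of the Bergman projection on the tube over the Lorentz cone in $\R^n$. B\'ekoll\'e, Bonami, Garrig\'os and Ricci \cite{BBGR} reduced that problem to a Littlewood--Paley inequality for a Whitney decomposition of the cone. Bonami and Nana \cite{BN} completed it using the decoupling theorem of Bourgain and Demeter \cite{BD}. We follow the same strategy, but the logarithmic shadow of $\cR$ is an arbitrary convex set, with no curvature and no group of symmetries. Two new ingredients are therefore needed. One is an induction on slices, which replaces the generalized power functions available on homogeneous cones \cite{BBGR,NT}. The other is Theorem \ref{T:dec}, a decoupling inequality for all convex bodies.

The closest predecessor of Theorem \ref{T:dec} known to us is Roy's $\ell^2$ decoupling for all convex plane curves \cite{Roy}. Our inequality holds in every dimension, but it is of $\ell^p$ type; no $\ell^2$ inequality is claimed. Its proof borrows the broad--narrow method of \cite{BG}, the doubling of scales of \cite{BD}, the Loomis--Whitney iteration of \cite{BCT,Guth}, and the removal of small amplitudes as in \cite{GMW}. The additional point is that a box which is thinner than in the round case harms local orthogonality, but there are few such boxes, and the two effects cancel at the exponent we need.

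The counterexample is given in Section \ref{S:break}. Section \ref{S:convex} contains the decoupling inequalities, and Section \ref{S:Reinhardt} proves the positive results. Duality, the Bergman projection and the Hartogs triangles are treated in Section \ref{S:appl}.

\section{Breakdown on a convex domain}\label{S:break}

\subsection{Logarithmic coordinates}\label{SS:log}
Let $D\subset\R^n$ be open and convex, and let $\cL=a+\Z^n$ with $a\in\R^n$. The space $L^p(D,\cL)$ consists of the functions $g(x,\theta)$ on $D\times\R^n$ such that $e^{-ia\cdot\theta}g$ is $2\pi$-periodic in each $\theta_j$ and
\[
\|g\|_D^p=\int_D\|g(x)\|_p^p\,dx<\infty .
\]
Here $\|g(x)\|_p$ is the $L^p$ norm in $\theta$ over a period cell. Write $g\sim\sum_{\xi\in\cL}\wh g(x,\xi)e^{i\xi\cdot\theta}$. Operators are first defined on the dense set of functions for which this sum is finite. Put
\[
E_\xi=e^{\xi\cdot(x+i\theta)},\qquad I(\xi)=\int_De^{\xi\cdot x}dx,\qquad \Gamma=\{\xi:I(\xi)<\infty\}.
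\]
Let $\cH^p(D,\cL)$ be the closed span of $\{E_\xi:\xi\in\cL\cap\Gamma\}$. Its elements are holomorphic in $x+i\theta$. If $D$ contains a line, this space is zero, so that case is excluded from now on. Then $\Gamma$ is the interior of the set where the support function $h(\xi)=\sup_{x\in D}\xi\cdot x$ is finite.

If $\cR$ is pseudoconvex, its logarithmic shadow $D=\{x:(e^{x_1},\dots,e^{x_n})\in\cR\}$ is convex. Take $a=\frac2p\one$, where $\one=(1,\dots,1)$. The map
\[
f\longmapsto e^{a\cdot(x+i\theta)}f(e^{x+i\theta})
\]
identifies $L^p(\cR)$ with $L^p(D,\cL)$ and sends $e_\alpha$ to $E_{\alpha+a}$. Fej\'er means in $\theta$ show that $A^p(\cR)$ is the closed span of its monomials.

Let $J$ be the set of $j$ for which $\cR$ meets $\{z_j=0\}$. Then $\alpha\in\cS(\cR,L^p)$ exactly when $\alpha+a\in\Gamma$ and $\alpha_j\ge0$ for $j\in J$. For $j\in J$, the set $D$ contains a ray on which only $x_j$ varies and $x_j\to-\infty$, so $\xi_j>0$ on $\Gamma$. Hence $\alpha+a\in\Gamma$ already forces $\alpha_j\ge-1$, and it forces $\alpha_j\ge0$ if $p\ge2$. Let $\bm Q$ delete the Fourier coefficients having $\alpha_j=-1$ for some $j\in J$. It is convolution in $\theta$ with a measure of mass at most $2^n$, and it projects $\cH^p(D,\cL)$ onto $A^p(\cR)$.

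Given an affine map $\kappa$, define $\bm T_\kappa$ by
\begin{equation}\label{E:T}
\wh{\bm T_\kappa g}(x,\xi)=\int_D\frac{e^{\xi\cdot x+\kappa(\xi)\cdot y}}{I(\xi+\kappa(\xi))}\,\wh g(y,\xi)\,dy,\qquad \xi\in\cL\cap\Gamma,
\end{equation}
with all other coefficients zero. Polar coordinates give
\[
\bm M^p=\bm Q\bm T_\kappa\ \text{ for }\kappa(\xi)=(p-1)\xi,\qquad
\wt{\bm B^p}=\bm T_\kappa\ \text{ for }\kappa(\xi)=\xi+\big(\tfrac2q-\tfrac2p\big)\one .
\]
In the first case, the substitution $x\mapsto(p-1)x$ turns the adjoint of $\bm T_\kappa$ into the operator of the same kind, with exponent $q$, on $L^q((p-1)D,\cL)$.

\subsection{Failure of complementation}
Let $n\ge3$. For $r\in\R^n$ put $\bar r=\frac1n\sum r_j$ and $\varphi(r)=\bar r+\frac1{2n}|r-\bar r\one|$. This function is convex, positively homogeneous, and increasing in each variable with slope at least $\frac1{2n}$. Hence
\begin{equation}\label{E:Vn}
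\cV_n=\{z\in\C^n:\varphi(|z_1|,\dots,|z_n|)<1\}
\end{equation}
is a bounded convex Reinhardt domain. Let $D_n$ be its logarithmic shadow. We have $\varphi(e^{x_1},\dots,e^{x_n})\ge1+\varphi(x)$, with equality up to $O(|x|^2)$. So the sets $\varepsilon^{-1}D_n$ increase, as $\varepsilon\downarrow0$, to $\Lambda=\{\varphi<0\}$, which is a Lorentz cone.

The next result contains Theorem \ref{T:main}(ii).

\begin{proposition}\label{P:break}
Let $p\ge p_n$, let $D$ be a dilate of $D_n$, and let $\cL$ be any translate of $\Z^n$. No bounded operator $\bm P:L^p(D,\cL)\to\cH^p(D,\cL)$ fixes all the $E_\xi$ with $\xi\in\cL\cap\Gamma$ and $\min_j\xi_j>2$.
\end{proposition}

\begin{proof}
Suppose $\bm P$ exists, with norm at most $A$. By averaging as in \cite{Rudin}, we may assume that it commutes with translations in $\theta$. Dilation gives an operator $\bm P_\varepsilon$ of the same norm for the base $D_\varepsilon=\varepsilon^{-1}D$ and the frequencies $\varepsilon\cL$. Below, the period cells carry Lebesgue measure. There are linear functionals $\mu_\xi$ with
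\begin{equation}\label{E:mu}
\bm P_\varepsilon\big(\phi(x)e^{i\xi\cdot\theta}\big)=\mu_\xi(\phi)E_\xi,\qquad
|\mu_\xi(\phi)|\le A\,\frac{\|\phi\|_{L^p(D_\varepsilon)}}{\|e^{\xi\cdot x}\|_{L^p(D_\varepsilon)}} .
\end{equation}
Let $\Lambda^*\subset\Gamma\subset(0,\infty)^n$ be the open cone where $\int_\Lambda e^{\xi\cdot x}dx<\infty$. If $\xi\in\varepsilon\cL$ lies in a fixed compact subset of $\Lambda^*$ and $\varepsilon$ is small, then $\mu_\xi(e^{\xi\cdot x})=1$.

Fix $x_0\in\Lambda$ and a nonzero $\chi\in C_c^\infty(\Lambda^*)$ with $\chi\ge0$. Put $F(z)=\int\chi(\xi)e^{\xi\cdot z}d\xi$. Choose an open set $U\Subset\Lambda$ such that
\begin{equation}\label{E:tail}
\int_{\Lambda\setminus U}e^{p\xi\cdot x}dx\le(2A)^{-p}\int_\Lambda e^{p\xi\cdot x}dx\qquad\text{for }\xi\in\operatorname{supp}\chi .
\end{equation}

The rays of $\Lambda$ form a hyperbolic space of dimension $n-1$. Choose a maximal $R$-separated set in it, with $R$ large. Let $B_j$ be the Lorentz boost taking the ray through $x_0$ to the $j$th point. Let $t_j$ be the distance between these two rays, and put $g_j=e^{t_j}B_j$. Then the sets $g_jU$ are disjoint, the points $g_j^{-1}x_0$ are bounded, and $\det g_j=e^{nt_j}$. Also $\#\{j:t_j\le t\}\gtrsim e^{(n-2)t}$ for large $t$. Since $p\ge p_n$ means $2n/(p-1)\le n-2$,
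\[
\sum_jb_j=\infty,\qquad\text{where } b_j=(\det g_j)^{-2/(p-1)} .
\]

Fix a finite set of indices $j$, and define
\[
F_j^\varepsilon=\varepsilon^n\det g_j\sum_{\xi\in\varepsilon\cL}\chi(g_j^T\xi)E_\xi,\qquad
G=\sum_jb_j1_{g_jU}(x)F_j^\varepsilon .
\]
By Poisson summation, $F_j^\varepsilon$ is a periodization in $\theta$, with unimodular factors, of the function $F(g_j^{-1}(x+i\theta))$, which decays rapidly in $\theta$. Hence, as $\varepsilon\to0$,
\[
\|G\|^p_{D_\varepsilon}\longrightarrow\|F\|^p_{L^p(U+i\R^n)}\sum_jb_j^p(\det g_j)^2=C\sum_jb_j .
\]
For small $\varepsilon$ we have $g_jU\subset D_\varepsilon\subset\Lambda$. So \eqref{E:mu} and \eqref{E:tail} give $|\mu_\xi(1_{g_jU}e^{\xi\cdot x})-1|\le\frac12$ for every $\xi$ occurring in $F_j^\varepsilon$. All coefficients of $F_j^\varepsilon$ are nonnegative, and therefore
\[
\operatorname{Re}\bm P_\varepsilon G(x_0,0)\ge\frac12\sum_jb_jF_j^\varepsilon(x_0,0)\longrightarrow\frac12\sum_jb_jF(g_j^{-1}x_0)\gtrsim\sum_jb_j .
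\]
The mean value inequality on a fixed polydisc about $x_0$ bounds the left side by $CA\|G\|_{D_\varepsilon}$. Thus $\sum b_j\lesssim(\sum b_j)^{1/p}$, uniformly over finite sets of indices. This contradicts the divergence of the series.
\end{proof}

\section{General convex bodies}\label{S:convex}

\subsection{Notation}
The constants in $\lesssim$, $\approx$ and $O(\cdot)$ never depend on the convex sets involved. The \emph{spectrum} of a function is the support of its Fourier transform, and $\psi(\partial)$ is the Fourier multiplier with symbol $\psi$.

\subsubsection{Metrics and boxes}
A \emph{metric} on an open subset of $\R^d$ is a family of norms $\|\cdot\|_\xi$ with the following property. If $\|v\|_\xi\le\frac14$, then $\xi+v$ lies in the set and $\frac12\|\cdot\|_\xi\le\|\cdot\|_{\xi+v}\le2\|\cdot\|_\xi$.

Choose a maximal family of disjoint balls of radius $10^{-3}$, each measured in the norm at its center. The concentric closed balls of radius $10^{-2}$ are the \emph{boxes}. A box $\sigma$ has center $\xi_\sigma$ and norm $\|\cdot\|_\sigma=\|\cdot\|_{\xi_\sigma}$, and $t\sigma$ is its concentric dilate. The sets $\frac12\sigma$ cover, and the sets $20\sigma$ have bounded overlap. There is a partition of unity $\psi_\sigma$ supported in the boxes, and there are cutoffs $\wt\psi_\sigma$ equal to $1$ on $\sigma$ and supported in $2\sigma$. Their derivatives in directions of unit $\|\cdot\|_\sigma$ length are uniformly bounded; see \cite[\S1.4]{Hor}.

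John's theorem reduces $\sigma$ to a Euclidean ball. So a symbol supported in $2\sigma$, whose derivatives of order at most $d+1$ in such directions are bounded by $M$, has a kernel of $L^1$ norm $O(M)$. Put
\[
f_\sigma=\psi_\sigma(\partial)f,\qquad [f]^p=\sum_\sigma\|f_\sigma\|_p^p .
\]
Interpolation between $p=1,2,\infty$ gives, for a sum over $N$ boxes,
\begin{equation}\label{E:flat}
\Big\|\sum\wt\psi_\sigma(\partial)g_\sigma\Big\|_p^p\lesssim N^{\max(p-2,0)}\sum\|g_\sigma\|_p^p .
\end{equation}
In the same way,
\begin{equation}\label{E:analysis}
\sum_\sigma\|\wt\psi_\sigma(\partial)g\|_p^p\lesssim\|g\|_p^p\qquad(p\ge2).
\end{equation}

\begin{lemma}\label{L:compare}
Let $f$ have spectrum in a set $E$, and let $A\ge1$.
\begin{itemize}
\item[(i)] If the norms $\|\cdot\|_\xi$, $\xi\in E$, agree within a factor $A$, and $E$ has diameter at most $A$ in them, then $E$ meets $O(A^C)$ boxes.
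\item[(ii)] Let $\pi$ be linear, and let a second metric, with boxes $\tau$, satisfy $\|\pi v\|'_{\pi\xi}\le A\|v\|_\xi$ for $\xi\in E$. Put $f_\tau=(\psi_\tau\circ\pi)(\partial)f$. Then each $\pi(\sigma\cap E)$ meets $O(A^C)$ boxes $\tau$, and $\sum_\tau[f_\tau]^p\lesssim A^C[f]^p$.
\item[(iii)] If in addition each $\pi^{-1}(\tau)\cap E$ meets at most $A$ boxes $\sigma$, then $\sum_\tau\|f_\tau\|_p^p\lesssim A^C[f]^p$. The same conclusion holds if $\pi$ is the identity and the two metrics agree within a factor $A$ on $E$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows by comparing volumes of the disjoint balls. For (ii), cut $\sigma\cap E$ into $O(A^d)$ sets of diameter $c/A$. The image of each meets $O(1)$ boxes $\tau$, and $\|(f_\tau)_\sigma\|_p\lesssim\|f_\sigma\|_p$. Part (iii) follows from (ii) and the triangle inequality.
\end{proof}

\subsubsection{The Macbeath metric}
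A \emph{body} is a bounded open convex set $K\subset\R^d$. Give it the metric whose unit ball at $\xi$ is the Macbeath region $\{v:\xi\pm v\in\ol K\}$. If $\ol K$ is defined by a family of affine inequalities $\ell\ge0$, then
\begin{equation}\label{E:Mac}
\|v\|_\xi=\sup_\ell\frac{|\ell(\xi+v)-\ell(\xi)|}{\ell(\xi)} ,
\end{equation}
which shows that this is a metric. It is affinely invariant, and it decreases when $K$ is enlarged.

Call $K$ \emph{normalized} if $B(0,1)\subset K\subset B(0,d)$. In that case, the unit ball at a point at distance $t$ from $\partial K$ contains $B(0,t)$ and has volume $O(t)$.

Let $K(\epsilon)$ be the set of points whose unit ball has volume at least $\epsilon|K|$. Let $\cD_d(\epsilon)$ be the least constant such that
\[
\|f\|_p^p\le\cD_d(\epsilon)\,[f]_K^p
\]
for all bodies $K\subset\R^d$, all choices of boxes, and all Schwartz functions $f$ with spectrum in $K(\epsilon)$. By Fubini's theorem, the same inequality holds for functions of more variables with spectrum in a cylinder over $K(\epsilon)$.

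\begin{theorem}\label{T:dec}
If $d\ge1$ and $2\le p<p_{d+1}$, there is an $s<1$ such that $\cD_d(\epsilon)\lesssim\epsilon^{-s}$.
\end{theorem}

The proof occupies Sections \ref{SS:caps}--\ref{SS:proofdec}. Parabolic rescaling is replaced by the following observation. Let $\pi$ be an orthogonal projection, possibly the identity, and let $\tau$ be a box of a body containing $\pi K$. Let $K_\tau$ be the interior of $K\cap\pi^{-1}(300\tau)$. If $\pi\xi\in2\tau$ and $\xi\pm v\in\ol K$, then $\|\pi v\|_\tau\le2$. So
\begin{equation}\label{E:same}
K\text{ and }K_\tau\text{ have the same norm at each point of }K\cap\pi^{-1}(2\tau).
\end{equation}
Suppose $K$ is normalized, up to a constant factor. Then $|K_\tau|\lesssim|\tau|$. If $\cD_d(\epsilon)\lesssim\epsilon^{-s_1}$ for all $\epsilon$, and $f$ has spectrum in $K(\epsilon)$, then Lemma \ref{L:compare} gives
\begin{equation}\label{E:rescale}
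\sum_{|\tau|\approx v}\|f_\tau\|_p^p\lesssim(v/\epsilon)^{s_1}[f]_K^p .
\end{equation}

\subsection{Caps}\label{SS:caps}
Let $d=m+1\ge2$, and let $K$ be normalized, with gauge $\varrho$ and polar body $K^\circ$. For $\zeta\ne0$ choose $y_\zeta\in K^\circ$ with $y_\zeta\cdot\zeta=\varrho(\zeta)$. Then $\frac1d\le|y_\zeta|\le1$. For small $\delta$, the body $K^\delta=(1+\delta)K$ is defined by the functions $\ell_y(\zeta)=1+\delta-y\cdot\zeta$, $y\in K^\circ$.

A \emph{$\delta$-cap} is a box $\tau$ of $K^\delta$ that meets $\{1-\frac{\delta}{100}\le\varrho\le1\}$. By \eqref{E:Mac},
\begin{equation}\label{E:shell}
|\varrho-1|\le\delta/2\quad\text{on }20\tau .
\end{equation}
The unit ball of $\|\cdot\|_\tau$ is comparable to an ellipsoid with semiaxes $\delta\approx w_0\le w_1\le\dots\le w_m$, in orthonormal directions $\mathbf e_0,\dots,\mathbf e_m$. A family of $N$ caps is \emph{uniform} if corresponding semiaxes are comparable throughout the family. Its caps then have volume $\approx v$ for some $v\lesssim\delta$. Fix $w\in[\delta,\sqrt\delta]$ with $w\approx\min(w_1,\sqrt\delta)$.

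\begin{lemma}\label{L:caps}
A uniform family of $\delta$-caps has the following properties.
\begin{itemize}
\item[(i)] $Nv\lesssim w^2$ and $N\lesssim w\,\delta^{-(m+1)/2}\le\delta^{-m/2}$.
\item[(ii)] $|y_\zeta-y_{\zeta'}|\lesssim\delta/w$ for $\zeta,\zeta'\in20\tau$.
\item[(iii)] The sets $2\tau+B(0,w)$ have bounded overlap.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We use the universal barrier of Nesterov and Nemirovskii \cite[Chapter 2]{NN}. This is a smooth convex function $b$ on the body $K^\delta$ with two properties. The ellipsoid $\{\xi+u:\nabla^2b(\xi)[u,u]<1\}$ lies in $K^\delta$, and $\nabla b(\xi)\cdot(\zeta-\xi)\le C_d$ for all $\xi,\zeta\in K^\delta$.

Thus $\nabla^2b(\xi)[u,u]\ge\|u\|_\xi^2$, and $|\nabla b|\lesssim1/\delta$ on the caps. The map $\xi\mapsto\xi+\delta\nabla b(\xi)$ is injective and sends the caps into a ball of radius $O(1)$. Its Jacobian there is $\gtrsim\prod_{i=0}^m(1+\delta/w_i^2)$. Hence
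\[
N\prod_{i=0}^m\Big(w_i+\frac\delta{w_i}\Big)\lesssim1 .
\]
The factor with $i=0$ is $\gtrsim1$. The factor with $i=1$ is $\gtrsim\max(w_1\delta/w^2,\delta/w)$. Each remaining factor is at least $\max(w_i,\sqrt\delta)$. Both estimates follow.

(ii) Let $y=y_\zeta$ with $\zeta\in20\tau$. Then $\ell_y(\xi_\tau)\approx\delta$. So $y\cdot\xi_\tau=1+O(\delta)$, and \eqref{E:Mac} gives $|y\cdot\mathbf e_i|\lesssim\delta/w$ for $i\ge1$. We may assume that $\delta/w$ is small. Then $|\mathbf e_0\cdot\xi_\tau|\gtrsim1$, and these relations determine $y$ up to $O(\delta/w)$.

(iii) Let $\zeta\in2\tau$ and $\zeta'\in2\tau'$ satisfy $|\zeta-\zeta'|\le cw$, with $c$ small. If $u\perp y_\zeta$, the estimates just obtained give $|u\cdot\mathbf e_0|\lesssim|u|\delta/w$, and hence $\|u\|_\tau\lesssim|u|/w$. Write $\zeta'=t(\zeta+u)$ with $u\perp y_\zeta$. Then $|u|\lesssim cw$, so $\zeta+u\in20\tau$. By \eqref{E:shell}, $t=1+O(\delta)$.

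It follows that $\|\zeta'-\zeta\|_\tau\lesssim1$, so $\ell_y(\zeta')\lesssim\ell_y(\zeta)$ for all $y\in K^\circ$. By symmetry the two are comparable, and so are the norms at $\zeta$ and $\zeta'$. Lemma \ref{L:compare}(i) shows that a ball of diameter $cw$ meets $O(1)$ of the sets $2\tau$.
\end{proof}

\subsection{Local averages}
Put $\omega_r(x)=r^{-d}(1+|x/r|^2)^{-d}$ and $\cA_rF=(|F|^2*\omega_r)^{1/2}$. Three standard facts will be used.

\begin{itemize}
\item[(A1)] $\cA_rF$ changes by a bounded factor over distance $r$, and $\omega_r*\omega_R\approx\omega_R$ for $r\le R$. If the spectrum of $F$ has diameter $O(1/r)$, then $|F|\lesssim\cA_rF$.
\item[(A2)] If the $1/r$-neighborhoods of the spectra of the $F_j$ overlap at most $M$ times, then $(\cA_r\sum F_j)^2\lesssim M\sum(\cA_rF_j)^2$.
\item[(A3)] If the $\psi_j$ have boundedly overlapping supports and $|\nabla^k\psi_j|\lesssim r^k$ for $k\le d$, then $\sum(\cA_r\psi_j(\partial)F)^2\lesssim(\cA_rF)^2$.
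\end{itemize}
For (A2), use a band-limited window and Plancherel's theorem. For (A3), note that $\cA_1F(0)$ is the $H^{-d}$ norm of $\wh F$, and dualize the bound for $(G_j)\mapsto\sum\psi_jG_j$ from $\ell^2(H^d)$ to $H^d$.

Suppose that $F$ has spectrum in $\{|\varrho-1|\le1/R\}$, and cut it smoothly into frequency cubes of side $1/R$. Since $K$ is convex, only $O((R/r)^m)$ nonzero pieces meet a given ball of radius $1/r$. So (A1)--(A3) give
\begin{equation}\label{E:Bern}
\cA_rF\lesssim(R/r)^{m/2}\cA_RF,\qquad1\le r\le R .
\end{equation}

The next lemma is a multilinear restriction estimate for Lipschitz graphs, proved by the method of \cite{BCT,Guth}. Let $U^R$ denote the $R$-neighborhood of a set $U$.

\begin{lemma}\label{L:ML}
Let $L\ge2$, $|y_i|\le1$ and $|\det(y_1,\dots,y_d)|\ge1/L$. Suppose that any two points $\zeta,\zeta'$ in the spectrum of $F_i$ satisfy
\begin{equation}\label{E:Lip}
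|y_i\cdot(\zeta-\zeta')|\le L^{-2}|\zeta-\zeta'|+1/R .
\end{equation}
Then for $1\le r\le R$ and every measurable set $U$,
\[
\int_U\prod_{i=1}^d(\cA_rF_i)^{2/m}\le C^{1+\log R/\log L}L^C\int_{U^R}\prod_{i=1}^d(\cA_RF_i)^{2/m},
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Use $y_i\cdot\zeta$ as frequency coordinates. This changes lengths by a factor $O(L)$, so it changes the averages by at most a power of $L$. Now \eqref{E:Lip} reads $|\zeta_i-\zeta_i'|\lesssim L^{-1}|\zeta-\zeta'|+1/R$.

Let $r\le r'\le\min(Lr,R)$. Cut $F_i$ smoothly into pieces $F_{i,Q}$, with $Q$ a frequency cube of side $1/r$. The spectrum of each piece has thickness $O(1/r')$ in the $i$th direction. Hence $|F_{i,Q}|^2\lesssim|F_{i,Q}|^2*\Omega_i$, where $\Omega_i$ is a weight of integral one, with polynomial decay of high order, adapted to a tube of radius $r$ and length $r'$ along the $i$th axis. By (A2),
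\[
(\cA_rF_i)^2\lesssim H_i:=\sum_Q|F_{i,Q}|^2*\Omega_i*\omega_r .
\]
On a cube of side $r'$, the function $H_i$ is comparable to a function independent of $x_i$. By (A3), its mean over the cube is $\lesssim(\cA_{r'}F_i)^2$ at each point of the cube. The Loomis--Whitney inequality now gives
\[
\int_U\prod(\cA_rF_i)^{2/m}\le C\int_{U^{r'}}\prod(\cA_{r'}F_i)^{2/m}.
\]
Iterate this at most $1+\log R/\log L$ times. The neighborhoods add up to one of radius $O(R)$, which can be replaced by $U^R$ using (A1).
\end{proof}

\subsection{A multilinear estimate}
Take $p=p_{d+1}=3+4/m$ and $0<\vartheta<1$. Let $k_0=\lceil(m+2dm+2)/\vartheta\rceil$. Given a small $\delta_1$, put $\delta_{k+1}=\delta_k^2$ and $\delta_*=\delta_{k_0}$.

\begin{lemma}\label{L:broad}
Let $f_1,\dots,f_d$ be Schwartz functions with spectra in $\{1-\frac{\delta_*}{100}\le\varrho\le1\}$. Let $y_i$ and $L$ be as in Lemma \ref{L:ML}, with $\delta_*^{-1}\le L^B$. For each $1\le k\le k_0$, assume the following.
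\begin{itemize}
\item[(a)] The $\delta_k$-caps meeting these spectra form a uniform family, with volumes $\approx v_k$.
\item[(b)] Condition \eqref{E:Lip} holds with $R=1/\delta_k$ on the union of the sets $2\tau$, taken over the $\delta_k$-caps that meet the spectrum of $f_i$.
\end{itemize}
Put $f_{i,\tau}=\psi_\tau(\partial)f_i$. Then
\[
\int\prod_{i=1}^d(\cA_1f_i)^{p/d}\lesssim_{\vartheta,B}L^C|\log\delta_*|^C\sum_{k=1}^{k_0}\frac{\delta_k^{-\vartheta}}{v_k}\sum_i\sum_{\delta_k\text{-caps }\tau}\|f_{i,\tau}\|_p^p ,
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Put $R_*=1/\delta_*$, $r_k=\delta_k^{-1/2}$ and $G_r=\prod_i(\cA_rf_i)^{2/d}$. Note that $r_{k+1}=1/\delta_k$.

\smallskip\noindent\emph{Step 1: choice of a scale.}
First consider the set where $\min_i\cA_1f_i\le R_*^{-dm}\max_i\cA_{R_*}f_i$. There $G_1^{1/2}\lesssim R_*^{-m/2}\max_i\cA_{R_*}f_i$, by \eqref{E:Bern}. So this set contributes $\lesssim R_*^{-mp/2}\sum_i\|f_i\|_p^p$. There are $O(R_*^{m/2})$ caps at scale $\delta_*$, so this is bounded by the term $k=k_0$. Discard this set.

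At each remaining point, the numbers $\cA_rf_i$, for $1\le r\le R_*$ and $1\le i\le d$, agree within a factor $R_*^C$. Put $u_k=r_k^mG_{r_k}/G_1$. Then $u_1\gtrsim1$ by \eqref{E:Bern}, and $u_{k_0+1}\le R_*^{m+2dm}$. It follows that
\begin{equation}\label{E:slow}
u_{k+1}\le\delta_k^{-\vartheta}u_k^2\qquad\text{for some }k\le k_0 .
\end{equation}
Indeed, otherwise $\log u_k/\log r_k$ would increase by $\vartheta$ at each step, starting from a value at least $-1$. This contradicts the choice of $k_0$.

Fix $k$. Write $\delta,N,v,w$ for the parameters of the $\delta_k$-caps, and put $R=1/\delta$. Let $U$ be the set of remaining points at which \eqref{E:slow} holds for this $k$ and
\[
\cA_1f_i\approx X_i,\qquad\cA_{1/w}f_i\approx Y_i,\qquad\cA_Rf_i\approx Z_i ,
\]
for given dyadic numbers $X_i,Y_i,Z_i$. Let $X,Y,Z$ be their geometric means. By \eqref{E:Bern}, $u_k\lesssim w^{-m}(Y/X)^2$ on $U$. If $U$ is not empty, \eqref{E:slow} therefore gives
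\begin{equation}\label{E:XYZ}
(Z/X)^{2/m}\lesssim\delta^{1-\vartheta}w^{-2}(Y/X)^{4/m} .
\end{equation}

\smallskip\noindent\emph{Step 2: removal of small amplitudes.}
Given thresholds $a_i>0$, define
\[
g_{i,\tau}=\wt\psi_\tau(\partial)\big(f_{i,\tau}1_{\{|f_{i,\tau}|>a_i\}}\big),\qquad g_i=\sum_\tau g_{i,\tau},\qquad
\mathcal E_i(a)=a^{p-2}\sum_\tau\int_{\{|f_{i,\tau}|>a\}}|f_{i,\tau}|^2 .
\]
Then $|f_{i,\tau}-g_{i,\tau}|\lesssim a_i$ and $\|g_i\|_2^2\lesssim a_i^{2-p}\mathcal E_i(a_i)$. Each cap contains a ball of radius $\approx1/R$, so the kernel of $\wt\psi_\tau(\partial)$ decays rapidly outside $B(0,R)$. Hence $\cA_Rg_{i,\tau}\lesssim\cA_Rf_{i,\tau}$, and (A2), (A3) give $\cA_Rg_i\lesssim\cA_Rf_i$.

The triangle inequality gives the first bound below, and Lemma \ref{L:caps}(iii) with (A2) gives the second:
\[
\cA_1(f_i-g_i)\lesssim Na_i,\qquad\cA_{1/w}(f_i-g_i)\lesssim\sqrt N\,a_i .
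\]
We make either one of two choices, with $c$ small:
\[
r=1,\quad a_i=cX_i/N;\qquad\text{or}\qquad r=1/w,\quad a_i=cY_i/\sqrt N .
\]
In both cases $\cA_rf_i\le2\cA_rg_i$ on $U^r$. Apply Lemma \ref{L:ML} to the $f_i$ between the radii $1$ and $r$, and then to the $g_i$ between the radii $r$ and $R$. Since $\cA_Rg_i\lesssim Z_i$ on $U^{2R}$,
\begin{align*}
X^{2d/m}|U|&\lesssim L^C\int_{U^{2R}}\prod(\cA_Rg_i)^{2/m}\lesssim L^CZ^{2/m}\int\prod(\cA_Rg_i)^{2/d}\\
&\lesssim L^CZ^{2/m}\prod\big(a_i^{2-p}\mathcal E_i(a_i)\big)^{1/d}.
\end{align*}
Let $\mathcal E$ be the sum of the $2d$ numbers $\mathcal E_i(a_i)$ arising from the two choices. Taking the better choice, and recalling that $p-2=1+4/m$, we obtain
\[
X^{2d/m}|U|\lesssim L^CZ^{2/m}\,\frac NX\Big(\frac{\sqrt N}Y\Big)^{4/m}\mathcal E .
\]
Now use \eqref{E:XYZ} and both estimates of Lemma \ref{L:caps}(i):
\begin{align*}
X^p|U|&\lesssim L^C(Z/X)^{2/m}(X/Y)^{4/m}N^{1+2/m}\mathcal E\\
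&\lesssim L^C\delta^{-\vartheta}\,(Nw^{-2})\,(\delta N^{2/m})\,\mathcal E\lesssim L^C\delta^{-\vartheta}v^{-1}\mathcal E .
\end{align*}

\smallskip\noindent\emph{Step 3: summation.}
Once one of the $3d$ dyadic numbers is fixed, the others have $O(|\log\delta_*|^{3d})$ possible values. The sum of $\mathcal E_i(a)$ over a dyadic progression of $a$ is $\lesssim\sum_\tau\|f_{i,\tau}\|_p^p$. Summing over the sets $U$ and over $k$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T:dec}}\label{SS:proofdec}
If $d=1$, then $K(\epsilon)$ meets $O(\log(2/\epsilon))$ boxes, and the theorem follows. Let $d\ge2$, and assume the theorem in dimension $d-1$.

Take $p=p_{d+1}$. Let $s_0$ be the infimum of the exponents $s$ for which $\cD_d(\epsilon)\lesssim\epsilon^{-s}$. It is finite, because $K(\epsilon)$ meets $O(1/\epsilon)$ boxes. It suffices to show that $s_0\le1$. Indeed, one can then interpolate the operator in \eqref{E:flat}, summed over the boxes meeting $K(\epsilon)$, between the exponents $2$ and $p_{d+1}$. At an intermediate exponent $p'$ this gives any $s>(p'-2)/(p_{d+1}-2)$.

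Suppose that $s_0>1$, and let $s_1>s_0$. For small $\epsilon$ we shall prove
\begin{equation}\label{E:goal}
\cD_d(\epsilon)\lesssim\epsilon^{-1/2}+\epsilon^{c-s_1},\qquad\text{with }c>0\text{ independent of }s_1 .
\end{equation}
For $s_1$ close to $s_0$ this contradicts the definition of $s_0$.

\subsubsection{Reductions}
Normalize $K$. Put $\vartheta=\frac12\min(1,s_0-1)$, and define the scales by $\delta_1=\delta_0^A$ and $\delta_*=\epsilon^{1/(2dp)}$. The constant $A$ is chosen below and depends only on $d$ and $s_0$. Thus $\delta_0$ is a fixed positive power of $\epsilon$.

Only $O(\delta_*^{-d})$ boxes of $K$ meet $\{\varrho\le1-\frac{\delta_*}{100}\}$. They account for the term $\epsilon^{-1/2}$. Sort the other boxes $\sigma$ by the dyadic sizes of the semiaxes of the unit balls of $K^{\delta_k}$ at $\xi_\sigma$, for $0\le k\le k_0$. The number of classes is bounded by a power of $|\log\epsilon|$, so it suffices to treat the sum of the $f_\sigma$ in one class. Call this sum $f$ again.

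For each $k$, the $\delta_k$-caps meeting the spectrum of $f$ now form a uniform family, with volumes $\approx v_k\lesssim\delta_k$. By \eqref{E:rescale},
\begin{equation}\label{E:Wk}
v_k^{-1}\sum_{\delta_k\text{-caps}}\|f_\tau\|_p^p\lesssim v_k^{s_1-1}\epsilon^{-s_1}[f]^p\lesssim\delta_k^{s_0-1}\epsilon^{-s_1}[f]^p .
\end{equation}

From here on, $\tau$ is a $\delta_0$-cap, and $N,w$ are the parameters at that scale. Suppose first that $w\le\delta_0^{(m+1)/(m+2)}$. Lemma \ref{L:caps}(i) gives
\[
N^{p-2}=N\cdot N^{4/m}\lesssim v_0^{-1}w^{2+4/m}\delta_0^{-2-2/m}\le v_0^{-1}.
\]
In this case \eqref{E:flat} and \eqref{E:Wk} give the bound in \eqref{E:goal}.

Otherwise put $L=\delta_0^{-1/(3m+6)}$ and $y_\tau=y_{\xi_\tau}$. By Lemma \ref{L:caps}(ii), $|y_\zeta-y_\tau|\le L^{-2}$ on $20\tau$. Tile $\R^d$ by cubes $Q$ of side $1/\delta_0$. Call $\tau$ \emph{significant} for $Q$ if $\|f_\tau\|_{L^p(Q)}\ge\frac1{2N}\|f\|_{L^p(Q)}$. Call $Q$ \emph{broad} if it has significant caps with $|\det(y_{\tau_1},\dots,y_{\tau_d})|\ge1/L$, and \emph{narrow} otherwise.

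\subsubsection{Broad cubes}
On a broad cube, put $f_i=f_{\tau_i}$. We have $|f_i|\lesssim\cA_1f_i$, and $\cA_1f_i$ varies by a factor at most $\delta_0^{-C}$ on $Q$. Hence
\[
\|f\|_{L^p(Q)}^p\lesssim\delta_0^{-C}\int_Q\prod(\cA_1f_i)^{p/d} .
\]
We check hypothesis (b) of Lemma \ref{L:broad}. The union in question lies in $20\tau_i$, because the metric of $K^{\delta_0}$ is smaller than that of $K^{\delta_k}$. For $\zeta,\zeta'$ in this union, \eqref{E:shell} gives
\[
y_\zeta\cdot(\zeta'-\zeta)\le\varrho(\zeta')-\varrho(\zeta)\le\delta_k .
\]
Replacing $y_\zeta$ by $y_{\tau_i}$, and then exchanging $\zeta$ and $\zeta'$, gives \eqref{E:Lip}.

There are at most $N^d$ tuples of caps. By Lemma \ref{L:broad} and \eqref{E:Wk}, the broad cubes contribute
\[
\lesssim\delta_0^{-C}|\log\epsilon|^C\,\delta_1^{\vartheta}\,\epsilon^{-s_1}[f]^p ,
\]
where $C$ depends only on $d$. The choice $A=(C+1)/\vartheta$ gives the bound in \eqref{E:goal}.

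\subsubsection{Narrow cubes}
Let $Q$ be narrow, and put $\mu=L^{-1/m}$. Choose significant caps successively, so that each $y_\tau$ is as far as possible from the span of its predecessors. This produces a unit vector $u$ with $|y_\tau\cdot u|\lesssim\mu$ for every significant $\tau$.

Take translates $\phi_Q$ of a Schwartz function with spectrum in $B(0,10^{-3}\delta_0)$, such that $|\phi_Q|\ge1$ on $Q$ and $\sum_Q|\phi_Q|^p\lesssim1$. Let $F$ be the sum of $\phi_Qf_\tau$ over the significant caps. Then $\|f\|_{L^p(Q)}\le2\|F\|_p$. The spectrum of $F$ lies in the corresponding sets $2\tau$, and so in $K^{\delta_0}(cv_0)$.

Let $\pi$ be the orthogonal projection onto $u^\perp$. On $2\tau$ we have $\ell_{y_\tau}\approx\delta_0$, and $\ell_{y_\tau}$ varies by $O(\mu)$ along the chords of $K^{\delta_0}$ parallel to $u$. So the projected spectrum lies within $O(\mu)$ of the boundary of $\pi K^{\delta_0}$. The boxes of $\pi K^{\delta_0}$ that meet it therefore have volume $O(\mu)$.

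Group these boxes by their dyadic volume $v$. Since $p<p_d$, the induction hypothesis applies to each group, with some $s<1$. Follow it by \eqref{E:rescale} for the body $K^{\delta_0}$. This gives
\[
\|F\|_p\lesssim\sum_{v\lesssim\mu}\big(v^{-s}(v/v_0)^{s_1}\big)^{1/p}[F]_{K^{\delta_0}}
\lesssim\Big(\mu^{1-s}v_0^{-s_1}\sum_\tau\|\phi_Qf_\tau\|_p^p\Big)^{1/p}.
\]
The right side no longer involves $u$. Sum the $p$th powers over $Q$ and apply \eqref{E:rescale} once more. The narrow cubes contribute $\lesssim\mu^{1-s}\epsilon^{-s_1}[f]^p$. This proves \eqref{E:goal}. \qed

\subsection{One more dimension}
If the boxes are long in the radial direction, the range of $p$ improves from $p<p_{n+1}$ to $p<p_n$. The first step of the proof is the passage from hypersurfaces to cones of Pramanik and Seeger \cite{PS}.

\begin{proposition}\label{P:cone}
Let $2\le p<p_n$. There is an $s<1$ with the following property. If $K\subset\R^n$ is a body and $f$ is a Schwartz function with spectrum in $E=\{\xi\in K(\epsilon):\|\xi\|_\xi\le1\}$, then $\|f\|_p^p\lesssim\epsilon^{-s}[f]_K^p$. If $n\le2$, the set $E$ meets $O(\log^2(2/\epsilon))$ boxes.
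\end{proposition}

\begin{proof}
The case $n=1$ is clear. Let $n=d+1\ge2$, let $s$ be given by Theorem \ref{T:dec}, and let $s<s'<1$.

\smallskip\noindent\emph{Step 1: a frustum.}
For a body $S\subset\R^d$ and a small $\nu$, put $\wh S=\{(t\zeta,t):\zeta\in S,\ |t-1|<2\nu\}$. By \eqref{E:Mac}, its metric at the points with $|t-1|\le\nu$ satisfies
\begin{equation}\label{E:frustum}
\|(u,r)\|\approx|r|/\nu+\|u-r\zeta\|_{S,\zeta} .
\end{equation}
Let $\cC(\epsilon)$ be the least constant in $\|f\|_p^p\le\cC(\epsilon)[f]_{\wh S}^p$, over all $S$ and all $f$ with spectrum in $\{(t\zeta,t):\zeta\in S(\epsilon),\ |t-1|\le\nu\}$. It is finite, and it vanishes for $\epsilon>1$. We claim that $\cC(\epsilon)\lesssim\epsilon^{-s'}$ when $\nu$ is a sufficiently small constant.

Affine maps of $S$ are induced by linear maps that fix $t$, so we may normalize $S$. Put $\delta=10^4d\nu$ and $\pi(u,r)=u$. Decompose $f=\sum f_\tau$ using the boxes $\tau$ of $S^\delta$. Lemma \ref{L:compare}(ii) applies with $A\approx1$, by \eqref{E:frustum}. The boxes that occur have $|\tau|\gtrsim\epsilon$, and $t\zeta\in\tau$ implies $\zeta\in2\tau$.

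If $|\tau|\ge C\delta$, the metrics of $S$ and $S^\delta$ are comparable on $2\tau$. Then the spectrum of $f_\tau$ meets $O(1)$ boxes of $\wh S$, so $\|f_\tau\|_p\lesssim[f_\tau]_{\wh S}$. For the other boxes, \eqref{E:same} and \eqref{E:frustum} allow us to replace $S$ by $S_\tau$, which gives $\|f_\tau\|_p^p\lesssim\cC(c\epsilon/|\tau|)[f_\tau]^p_{\wh S}$. Apply Theorem \ref{T:dec} in the first $d$ variables, once to the large boxes and once for each dyadic volume $v\le C\delta$:
\[
\cC(\epsilon)^{1/p}\le C\epsilon^{-s/p}+C\sum_{v\le C\delta}v^{-s/p}\,\cC(c\epsilon/v)^{1/p} .
\]
The constants here do not depend on $\nu$. For small $\nu$ we have $c/v\ge2$ in the sum, and $C\sum_vv^{-s/p}(v/c)^{s'/p}\le\frac12$. The claim follows by induction on $\lfloor\log_2(1/\epsilon)\rfloor$.

\smallskip\noindent\emph{Step 2: slicing $K$.}
After a linear map, $K$ is a translate of a normalized body. Then $|\xi|\lesssim1$ on $E$, and the unit balls at points of $E$ contain $B(0,c\epsilon)$. Use a smooth partition of unity in $\xi_n$ to cut $f$ into $O(\log(2/\epsilon))$ pieces. One has spectrum in $\{|\xi_n|\le c\nu\epsilon\}$, and the others have spectra in slabs $\{|\xi_n/t_0-1|\le\nu\}$. A translation by $c\epsilon$ in $\xi_n$ makes the first slab one of the second kind, with $\|\xi\|_\xi\le2$ in place of $\|\xi\|_\xi\le1$.

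Consider one piece, scale so that $t_0=1$, and let $S=\{\zeta:(\zeta,1)\in K\}$. If $\xi=(t\zeta,t)$ lies in the spectrum, then $\|\xi/t-\xi\|_\xi\le4\nu$. So $\zeta\in S$, and $\|(u,0)\|_{K,\xi}\approx\|u\|_{S,\zeta}$.

Let $b$ be the width of $K$ in the last coordinate. The largest section of a symmetric convex set is the central one. So the unit ball of $K$ at $(\zeta,1)$ has volume at most $b$ times that of $S$ at $\zeta$. Since $|K|\ge b|S|/n$, it follows that $\zeta\in S(c\epsilon)$.

Finally, $(u,r)=(u-r\zeta,0)+r\xi/t$ and $\|\xi\|_\xi\le2$. Hence the metrics of $K$ and $\wh S$ are comparable on the spectrum, with constants depending on $\nu$ for the bound $\|\cdot\|_K\lesssim\|\cdot\|_{\wh S}$, while in the other direction
\[
\|(u,r)\|_{\wh S}\lesssim|r|/\nu+\|(u,r)\|_K .
\]
More precisely, only the first bound and this display are needed, since $|r|\le2\nu$ for the difference of two points of the slab. Together with Lemma \ref{L:compare}(i), (ii), they show that within the spectrum each box of either body meets $O(1)$ boxes of the other.

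Step 1 now bounds each piece. The logarithmic number of pieces is absorbed by increasing $s'$. If $n=2$, then $S(c\epsilon)$ meets $O(\log(2/\epsilon))$ boxes, which gives the last assertion.
\end{proof}

These inequalities also hold for finite sums $\sum c_\xi e^{i\xi\cdot\theta}$, $\xi\in\cL$, with norms taken over a period cell. To see this, multiply by $\phi(\varepsilon\theta)$, where $\wh\phi\in C_c^\infty$, and let $\varepsilon\to0$.

\section{Reinhardt domains}\label{S:Reinhardt}

Return to the notation of Section \ref{SS:log}. Multipliers now act in the variable $\theta$. A \emph{polynomial} is a finite combination of the $E_\xi$ with $\xi\in\cL\cap\Gamma$.

\subsection{The metric on the cone of frequencies}
For $\xi\in\Gamma$ define
\[
\lambda_\xi(x)=1+h(\xi)-\xi\cdot x,\qquad C_\xi=\{x\in D:\lambda_\xi(x)<2\},\qquad V_\xi=|C_\xi| .
\]
The set $C_\xi$ is bounded, and $\inf_D\lambda_\xi=1$. Dilating about a point of $\ol D$ where $\lambda_\xi=1$ shows that, for $T\ge1$, $c>0$ and $x,y\in D$,
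\begin{equation}\label{E:dilate}
\begin{gathered}
|\{x\in D:\lambda_\xi(x)<T\}|\le T^nV_\xi,\qquad\int_De^{-c\lambda_\xi}\approx V_\xi,\\
y-x\in\max(\lambda_\xi(x),\lambda_\xi(y))\,(C_\xi-C_\xi).
\end{gathered}
\end{equation}
Put
\[
\|v\|_\xi=\sup_{x,y\in D}\frac{|v\cdot(x-y)|}{\lambda_\xi(x)+\lambda_\xi(y)} .
\]
By \eqref{E:dilate}, this is comparable to $\sup_{x,y\in C_\xi}|v\cdot(x-y)|$. So its unit ball has volume $\approx1/V_\xi$. If $\|v\|_\xi\le c<1$, the identity $\lambda_{\xi+v}(x)=1+\sup_y(\xi+v)\cdot(y-x)$ gives $|\lambda_{\xi+v}-\lambda_\xi|\le2c\lambda_\xi$. Hence these norms form a metric on $\Gamma$. For a box $\sigma$ of this metric, write $\lambda_\sigma,C_\sigma,V_\sigma$ for the objects attached to its center.

Call $x\in D$ \emph{$A$-central} for $\xi$ if $\lambda_\xi(x)\le A$ and $x+A^{-1}(C_\xi-C_\xi)\subset\ol D$. Let $U_\xi$ be the John ellipsoid of $C_\xi$, shrunk by half about its center. Then $|U_\xi|\approx V_\xi$, and the points of $U_\xi$ are $4n$-central.

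\begin{lemma}\label{L:central}
Let $A\ge1$.
\begin{itemize}
\item[(i)] A set of $\xi\in\Gamma$ for which the functions $\lambda_\xi$ agree within a factor $A$ meets $O(A^C)$ boxes.
\item[(ii)] If $x$ is $A$-central for $\xi$, then $x-(y-x)/(A^2\lambda_\xi(y))\in\ol D$ for all $y\in D$.
\item[(iii)] If some point is $A$-central for both $\xi$ and $\eta$, then $\lambda_\xi$ and $\lambda_\eta$ agree within a factor $2A^3$.
\item[(iv)] The integral of $e^{-\lambda_\xi}$ over the points that are not $A$-central is $o(1)V_\xi$ as $A\to\infty$, uniformly in $\xi$ and $D$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), the norms agree within a factor $A$. Also $\|\xi-\eta\|_\xi\le A+1$, because $(\xi-\eta)\cdot(x-y)$ is the increment of $\lambda_\eta-\lambda_\xi$ from $y$ to $x$. Apply Lemma \ref{L:compare}(i).

Part (ii) follows from \eqref{E:dilate}. For (iii), put $t=1/(A^2\lambda_\xi(y))$. The affine function $\lambda_\eta$ is positive at the point in (ii), so $t\lambda_\eta(y)\le(1+t)\lambda_\eta(x)\le2A$. Now exchange $\xi$ and $\eta$.

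For (iv), the set $\{\lambda_\xi\ge T\}$ contributes little when $T$ is large, by \eqref{E:dilate}. Normalize the body $D\cap\{\lambda_\xi<T\}$. If $A\ge T$, its points at distance at least $2n/A$ from its boundary are $A$-central. The others form a fraction $O(1/A)$ of its volume.
\end{proof}

Let $F$ be a polynomial with spectrum in $\sigma$, and let $x\in D$, $y\in C_\sigma$. Then $F(x)$ is obtained from $F(y)$ by the multiplier $\wt\psi_\sigma(\xi)e^{\xi\cdot(x-y)}$. On $2\sigma$ the exponent equals $\lambda_\xi(y)-\lambda_\xi(x)\le4-\lambda_\sigma(x)/2$. Each derivative in a unit direction costs a factor $O(\lambda_\sigma(x))$. Hence $\|F(x)\|_p\lesssim e^{-\lambda_\sigma(x)/3}\|F(y)\|_p$. Integration in $x$, or in $y$, gives
\begin{equation}\label{E:local}
\|F\|_D^p\lesssim V_\sigma\|F(y)\|_p^p,\qquad\|F(x)\|_p^p\lesssim e^{-\lambda_\sigma(x)/3}\,V_\sigma^{-1}\|F\|_D^p .
\end{equation}

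\subsection{Decoupling on one torus}
For $x\in D$, let $W(x)$ be the volume of the polar set $(D-x)^\circ$.

\begin{lemma}\label{L:torus}
Let $2\le p<p_n$. There are $s\in(0,1)$ and $C$ such that every polynomial $F$ satisfies
\[
\|F(x)\|_p^p\lesssim\sum_\sigma\lambda_\sigma(x)^C\,\big(V_\sigma W(x)\big)^s\,\|F_\sigma(x)\|_p^p ,\qquad x\in D.
\]
If $n\le2$, then $\sum_\sigma(V_\sigma W(x))^{-t}e^{-c\lambda_\sigma(x)}\lesssim1$ for all $t,c>0$.
\end{lemma}

\begin{proof}
Translate so that $x=0$. Then $h\ge0$ and $\lambda_\xi(0)=1+h(\xi)$. Group the boxes by the dyadic sizes $\lambda_\sigma(0)\approx T$ and $V_\sigma W(0)\approx M$. Adjust $T\ge1$ by a constant factor so that $h\le T$ on the group.

Let $K$ be the interior of $\{h\le2T\}$. This is a body of volume $(2T)^nW(0)$, defined by the functions $2T-\xi\cdot y$, $y\in D$. For $\xi$ in the group,
\[
\tfrac13\big(\lambda_\xi(y)+\lambda_\xi(0)\big)\le2T-\xi\cdot y\le2T\lambda_\xi(y).
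\]
So \eqref{E:Mac} gives $\frac13\|v\|_{K,\xi}\le\|v\|_\xi\le2T\|v\|_{K,\xi}$. In particular $\xi\in K(c/(T^nM))$, which forces $T^nM\gtrsim1$. Also $\|\xi\|_{K,\xi}\le1$, because $0$ and $2\xi$ lie in $\ol K$.

By Proposition \ref{P:cone} and Lemma \ref{L:compare}(iii), the sum of the $F_\sigma(0)$ over the group satisfies the first inequality, with the factor $T^C(T^nM)^s$. Sum over the groups by H\"older's inequality, increasing $C$ and increasing $s$ slightly. If $n\le2$, the group has $O(T^C\log^2(2+T^nM))$ boxes, which gives the second inequality.
\end{proof}

\subsection{Decoupling in the Bergman norm}

\begin{theorem}\label{T:Bergdec}
Let $1\le p<p_n$. Every polynomial $F$ satisfies
\[
\|F\|_D^p\lesssim\sum_\sigma\|F_\sigma\|_D^p ,
\]
with a constant depending only on $n$ and $p$.
\end{theorem}

\begin{proof}
For $p\le2$, apply \eqref{E:flat} for each $x$. For $p>2$ we use induction on $n$.

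Write $x=(x',t)$ and $\xi=(\xi',\xi_n)$, and let $D_t$ be a nonempty slice of $D$. Let $\tau$ run over the boxes associated with $D_t$, and mark the other objects attached to $D_t$ by a superscript $t$. Choose $x_\tau=(x'_\tau,t)$ with $x_\tau'\in U^t_\tau$. Write $\sigma\sim\tau$ if $\xi'\in\tau$ for some $\xi\in\sigma$. When $n=1$ the slice is a point; then take a single $\tau$, with $V_\tau^t=1$.

Since $p<p_{n-1}$ when $n\ge2$, the induction hypothesis applies for each fixed $\theta_n$. Combined with \eqref{E:local} on $D_t$, it gives
\[
\int_{D_t}\|F(x',t)\|_p^p\,dx'\lesssim\sum_\tau V_\tau^t\,\Big\|\sum_{\sigma\sim\tau}F_\sigma(x_\tau)\Big\|_p^p .
\]
Apply Lemma \ref{L:torus} at $x_\tau$, and then \eqref{E:local} on $D$. The right side is $\lesssim\sum_\sigma k_\sigma(t)\|F_\sigma\|_D^p$, where
\[
k_\sigma(t)=\sum_{\tau\sim\sigma}\frac{V_\tau^t}{V_\sigma}\big(V_\sigma W(x_\tau)\big)^se^{-\lambda_\sigma(x_\tau)/4} .
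\]
It remains to bound $k_\sigma$ by a function with integral $O(1)$.

Fix $\sigma$ and $t$, and let $T$ be the dyadic number with $T\le\inf_{D_t}\lambda_\sigma<2T$. For $\xi\in\sigma$, the functions $\lambda_\xi(\cdot,t)$ and $\lambda^t_{\xi'}$ differ by a nonnegative constant of size $O(T)$. Hence
\begin{equation}\label{E:slice}
\lambda_\tau^t\lesssim\lambda_\sigma(\cdot,t)\lesssim T\lambda_\tau^t\qquad\text{whenever }\tau\sim\sigma .
\end{equation}
By Lemma \ref{L:central}(i), there are $O(T^C)$ such $\tau$.

Let $\Omega_T=\{x\in D:\lambda_\sigma(x)<C_0T\}$. By \eqref{E:slice}, the constant $C_0$ can be chosen so that $\Omega_T\supset C_\tau^t\times\{t\}$. Let the interval $J_T$ be the projection of $\Omega_T$ to the last axis. Convexity and \eqref{E:dilate} give
\begin{equation}\label{E:vol}
V_\tau^t\,|J_T|\le n|\Omega_T|\lesssim T^nV_\sigma .
\end{equation}

Next we estimate $W(x_\tau)$. Let $0<r<\dist(t,\partial J_T)$, choose $a^\pm\in\Omega_T$ at heights $t\pm r$, and let $a$ be their midpoint. By \eqref{E:slice}, $\lambda_\tau^t(a')\lesssim T$. Lemma \ref{L:central}(ii) for $D_t$ shows that $x_\tau$ is a convex combination of $a$ and another point of $\ol D$, in which $a$ has a weight $\beta\gtrsim1/T$. Replacing $a$ by $a^\pm$ in this combination gives $x_\tau\pm\beta(a^+-a)\in\ol D$.

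The set $\ol D-x_\tau$ also contains a centered horizontal ellipsoid of measure $\approx V_\tau^t$. So it contains a symmetric convex set of volume $\gtrsim V_\tau^tr/T$. By John's theorem,
\[
W(x_\tau)\lesssim\frac{T}{V_\tau^t\dist(t,\partial J_T)} .
\]
Together with \eqref{E:vol}, this yields
\[
k_\sigma(t)\lesssim T^Ce^{-T/4}\,|J_T|^{s-1}\dist(t,\partial J_T)^{-s},\qquad t\in J_T .
\]
Since $s<1$, the integral of the right side over $J_T$ is $O(T^Ce^{-T/4})$. Summation over dyadic $T\ge1$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}(i)}
Define $\bm P=\sum_\sigma\bm P_\sigma$, where
\[
\wh{\bm P_\sigma g}(x,\xi)=\frac{\psi_\sigma(\xi)}{|U_\sigma|}\int_{U_\sigma}e^{\xi\cdot(x-y)}\,\wh g(y,\xi)\,dy .
\]
Then $\bm PE_\xi=E_\xi$ for $\xi\in\cL\cap\Gamma$. The function $\bm P_\sigma g$ is the average, over $y\in U_\sigma$, of the polynomial whose value at $y$ is $\psi_\sigma(\partial)g(y)$. So \eqref{E:local} gives
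\[
\|\bm P_\sigma g\|_D^p\lesssim\int_{U_\sigma}\|g(y)\|_p^p\,dy .
\]
The sets $U_\sigma$ have bounded overlap, by Lemma \ref{L:central}(iii) and (i). Theorem \ref{T:Bergdec} now yields
\[
\|\bm Pg\|_D^p\lesssim\sum_\sigma\|\bm P_\sigma g\|_D^p\lesssim\|g\|_D^p .
\]
Thus $\bm P$ is a bounded projection onto $\cH^p(D,\cL)$, and $\bm Q\bm P$ is a bounded projection onto $A^p(\cR)$. \qed

\subsection{Projections given by monomials}

\begin{proposition}\label{P:T}
Let $\kappa(\xi)=c_1\xi+b$ with $c_1>0$. Suppose that $\kappa(\xi)\in\Gamma$ and $\lambda_{\kappa(\xi)}\approx\lambda_\xi$, uniformly for $\xi\in\cL\cap\Gamma$. Then the operator $\bm T_\kappa$ of \eqref{E:T} is bounded on $L^p(D,\cL)$ for $2\le p<p_n$. If $n\le2$, then $|\bm T_\kappa|$ is bounded for $1<p<\infty$.
\end{proposition}

\begin{proof}
Use the boxes of a large constant multiple of the metric. By Lemma \ref{L:compare}, this affects only the constants in the results above. For a box $\sigma$ meeting $\cL$, we then have $\kappa(\xi)\in\Gamma$ and $\lambda_{\kappa(\xi)}\approx\lambda_\xi\approx\lambda_\sigma$ throughout $2\sigma$.

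Fix $x_0\in C_\sigma$. The symbol in \eqref{E:T} equals
\[
e^{\xi\cdot(x-x_0)}\,e^{\kappa(\xi)\cdot(y-x_0)}\Big(\int_De^{(\xi+\kappa(\xi))\cdot(u-x_0)}du\Big)^{-1}.
\]
The three exponents are $O(1)-\lambda_\xi(x)$, $O(1)-\lambda_{\kappa(\xi)}(y)$ and $O(1)-\lambda_\xi(u)-\lambda_{\kappa(\xi)}(u)$. A derivative in a unit direction brings down a factor $O(\lambda_\sigma)$, evaluated at $x$, $y$ or $u$. By \eqref{E:dilate}, the integral is $\approx V_\sigma$ and its derivatives are $O(V_\sigma)$. So the product of the symbol with $\psi_\sigma$ has a kernel in $\theta$ of $L^1$ norm
\begin{equation}\label{E:kernel}
\lesssim V_\sigma^{-1}e^{-c\lambda_\sigma(x)}e^{-c\lambda_\sigma(y)} .
\end{equation}
H\"older's inequality gives $\|(\bm T_\kappa g)_\sigma\|_D\lesssim\|\wt\psi_\sigma(\partial)g\|_D$. The first assertion follows from Theorem \ref{T:Bergdec} and \eqref{E:analysis}.

Now let $n\le2$. After normalizing the body $D\cap\{\lambda_\sigma<T\}$, the affine invariant $V_\sigma W(x)$ is bounded on it by a constant times the inverse square of the distance to its boundary. Hence $\int_D(V_\sigma W)^{1/4}e^{-c\lambda_\sigma}\lesssim V_\sigma$. H\"older's inequality and the last part of Lemma \ref{L:torus} give
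\[
\int_D\Big(\sum_\sigma|a_\sigma|V_\sigma^{-1/p}e^{-c\lambda_\sigma}\Big)^p
\lesssim\sum_\sigma\frac{|a_\sigma|^p}{V_\sigma}\int_D(V_\sigma W)^{1/4}e^{-c\lambda_\sigma}\lesssim\sum_\sigma|a_\sigma|^p .
\]
So $a\mapsto\sum a_\sigma V_\sigma^{-1/p}e^{-c\lambda_\sigma}$ is bounded from $\ell^p$ to $L^p(D)$. Compose this map with the adjoint of the corresponding map for $q$. By \eqref{E:kernel}, the composition, applied to $y\mapsto\|g(y)\|_p$, dominates $x\mapsto\||\bm T_\kappa|g(x)\|_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:MBP}]
Clearly $\lambda_{(p-1)\xi}\approx\lambda_\xi$. So Proposition \ref{P:T} shows that $\bm M^p$ is bounded if $2\le p<p_n$, and that $|\bm M^p|$ is bounded if $n\le2$. If $2<q<p_n$, apply the proposition to the adjoint described in Section \ref{SS:log}.

Conversely, if $p\ge p_n$, then $\bm M^p$ is unbounded on $\cV_n$ by Proposition \ref{P:break}. If $q\ge p_n$, apply Proposition \ref{P:break} to the adjoint, which acts on $L^q((p-1)D_n,\cL)$.
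\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sub}]
Suppose $\wt{\bm B^p}$ is bounded. Taking the $\alpha$th Fourier component is a contraction on $L^p$, so the operators $f\mapsto\langle f,e_\alpha\rangle e_\alpha/\|e_\alpha\|_2^2$ are uniformly bounded. Their norms are the ratios in \eqref{E:test}.

Conversely, assume \eqref{E:test}. For $\alpha\in\cS(\cR,L^p)$ put $\xi=\alpha+\frac2p\one$ and $\eta=\alpha+\frac2q\one=\kappa(\xi)$. Since $\cR$ is bounded, $e_\alpha\in L^q$, so $\eta\in\Gamma$. By \eqref{E:dilate}, condition \eqref{E:test} says that
\[
\int_De^{-\lambda_\xi}e^{-\lambda_\eta}\gtrsim V_\xi^{1/p}V_\eta^{1/q} .
\]
By H\"older's inequality and Lemma \ref{L:central}(iv), the points that fail to be $A$-central for $\xi$ or for $\eta$ contribute $o(1)V_\xi^{1/p}V_\eta^{1/q}$ as $A\to\infty$. So, for an $A$ independent of $\alpha$, some point is $A$-central for both. Lemma \ref{L:central}(iii) gives $\lambda_\xi\approx\lambda_\eta$, and Proposition \ref{P:T} applies.

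Finally, $\wt{\bm B^p}g$ is the unique nearest point to $g$ in the $L^2$ closure of $A^p(\cR)$, and it now belongs to $A^p(\cR)$ itself.
\end{proof}

\section{Duality and the Bergman projection}\label{S:appl}

\subsection{Duality}
The dual of the range of a bounded projection is isomorphic to the range of its adjoint. Theorem \ref{T:MBP} therefore gives the following description, which was obtained for monomial polyhedra in \cite{CE}.

\begin{corollary}
Let $\cR\subset\C^n$ be a pseudoconvex Reinhardt domain and let $\max(p,q)<p_n$. The $L^2$ pairing identifies $A^p(\cR)'$, with equivalent norms, with the closed span in $L^q(\cR)$ of the functions $e_\alpha|e_\alpha|^{p-2}$, $\alpha\in\cS(\cR,L^p)$.
\end{corollary}

\subsection{The Bergman projection}

\begin{corollary}
Let $\cR\subset\C^n$ be a bounded pseudoconvex Reinhardt domain and let $\max(p,q)<p_n$. Then $\bm B$ is bounded on $L^p(\cR)$ if and only if
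\[
\sup_{\alpha\in\cS(\cR,L^2)}\frac{\|e_\alpha\|_p\,\|e_\alpha\|_q}{\|e_\alpha\|_2^2}<\infty .
\]
\end{corollary}

\begin{proof}
Since $\bm B$ is self-adjoint, assume $p\ge2$. Necessity is proved as in Theorem \ref{T:sub}. If the supremum is finite, then $\cS(\cR,L^2)=\cS(\cR,L^p)$. So $\bm B=\wt{\bm B^p}$, and Theorem \ref{T:sub} applies.
\end{proof}

In $\C^2$ both corollaries cover every $1<p<\infty$.

\subsection{Generalized Hartogs triangles}
Let $\h_\gamma=\{|z_1|^\gamma<|z_2|<1\}$ with $\gamma>0$. Put $k=\alpha_2+\alpha_1/\gamma$ and $c=2+2/\gamma$. For $p\ge2$, the allowable indices are those with $\alpha_1\ge0$ and $k>-c/p$. For $1\le r\le p$ they satisfy
\[
\|e_\alpha\|_r^r=\frac{4\pi^2}{(r\alpha_1+2)(rk+c)} .
\]
The ratio in \eqref{E:test} is thus comparable to
\[
\frac{2k+c}{(pk+c)^{1/p}(qk+c)^{1/q}} .
\]
If $\gamma$ is rational, the values of $k$ form a discrete set, and this ratio is bounded. Theorem \ref{T:sub} then gives the theorem of \cite{CEM} on sub-Bergman projections.

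If $\gamma$ is irrational, the values of $k$ are dense, and for $p>2$ the ratio is unbounded as $k\downarrow-c/p$. So $\wt{\bm B^p}$ is unbounded on $L^p(\h_\gamma)$ for every $p>2$. By Theorem \ref{T:MBP}, the operator $\bm M^p$ is nevertheless a bounded projection onto $A^p(\h_\gamma)$ for every $1<p<\infty$.

\end{document}
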